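\documentclass{article}
\title{Finitary codings and stochastic domination beyond summable influences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\sA{\mathsf{A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\maketitle

\begin{abstract}
We give a general criterion for a random field to be a finitary factor of an IID process. It asks that long-range dependence be small in operator norm on $\ell^2$, and requires neither summable influences, nor monotonicity, nor uniqueness of the Gibbs measure. We deduce that an Ising model on $\Z^d$ is a finitary factor of IID whenever the Fourier transform of its interaction is continuous and has oscillation less than one, even if the interaction is not summable. We also deduce that on every transitive graph, the free and plus states of the Ising ferromagnet are finitary factors of IID at all inverse temperatures below the threshold for $\ell^2$-boundedness of the two-point function. On nonamenable graphs this range can extend far into the regime of phase coexistence. The criterion rests on a stochastic domination result: a weak Lipschitz signal added to independent noise can be made to vanish outside a sparse Bernoulli percolation.
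\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite connected graph of maximum degree $\Delta<\infty$, and let $\Gamma$ be a group of automorphisms of $G$. A process $X=(X_v)_{v\in V}$ is a \textbf{finitary factor of IID (FFIID)} if it has the law of a $\Gamma$-equivariant function of an IID process, where the value at each $v$ is determined by exploring the IID process in a ball $B_R(v)$ whose radius is an almost surely finite stopping time.

The usual ways of constructing such codings rely on monotonicity, on a decoupling property, or on worst-case bounds on the combined influence of distant sites. Bounds of the last kind are $\ell^1$ conditions. In this paper we show that $\ell^2$ conditions suffice.

Say that a map $z\mapsto Y(z)=(Y_v(z))_v$ of countably many real variables is \textbf{$\eps$-stable} if each $Y_v$ is a continuous function of finitely many of the variables, and
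\begin{equation}\label{eq:stable}
 \|Y(z)-Y(z')\|_{\ell^2(A)}\le \eps\big(\|z-z'\|_2+\sqrt{|A|}\big)\qquad\text{for all $z,z'$ and all finite $A$.}
\end{equation}
This inequality holds for every map that is $\eps$-Lipschitz on $\ell^2$, and it leaves room for small uniform errors.

Let $\omega$ be an FFIID process. Let $\xi^1,\xi^2,\dots$ be IID processes of standard Gaussian vectors, each of some finite dimension. Let $L$ be an IID process with the logistic distribution, $\P(L_v\le x)=(1+e^{-x})^{-1}$. All of these are taken to be independent.

\begin{thm}\label{thm:main}
For $n\ge1$, let $Y^n$ be a real-valued equivariant function of $(\omega,\xi^1,\dots,\xi^n)$ such that $Y^n_v$ depends only on the variables in $B_{r_n}(v)$, where $r_n\ge1$. Suppose that, almost surely, $Y^n$ is $\eps_n$-stable as a function of $\xi^n$, and
\[ \big|\E[Y^n_v\mid\omega,\xi^1,\dots,\xi^{n-1}]\big|\le\eps_n\qquad\text{for all }v\in V. \]
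Suppose also that
\[ \text{(a)}\quad\sum_n n\eps_n\sqrt{r_n}<\infty,\qquad\text{or}\qquad\text{(b)}\quad G=\Z^d\ \text{ and }\ \sum_n n\eps_n<\infty. \]
Then $L+\sum_nY^n$ is a finitary factor of an IID process.
\end{thm}

The assumptions are unaffected by multiplying every $Y^n$ by the same constant, so the noise may be taken arbitrarily weak. In case (b) the ranges $r_n$ are unrestricted. In either case, the $\ell^1$ norm of the gradient of $Y^n_v$ may be as large as $\eps_n|B_{r_n}(v)|^{1/2}$, which need not be bounded.

Our first application concerns long-range interactions. Let $\hat J$ be a real even function on $(\R/2\pi\Z)^d$. The Ising model on the torus $(\Z/N\Z)^d$ with symbol $\hat J$ is the measure on $\pm1$-valued configurations given by
\[ \mu_N(\sigma)\propto\exp\Big(\frac12\sum_{u,v}J_N(u-v)\sigma_u\sigma_v\Big),\qquad J_N(v):=\frac1{N^d}\sum_{k\in(\Z/N\Z)^d}\hat J\big(\tfrac{2\pi k}N\big)e^{2\pi i k\cdot v/N}. \]
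If $\hat J$ is the Fourier transform of a summable interaction $J$, this is the usual model with periodic boundary conditions.

\begin{thm}\label{thm:long-range}
Let $G=\Gamma=\Z^d$, $d\ge1$. Suppose that $\hat J$ is continuous and $\max\hat J-\min\hat J<1$. Then $\mu_N$ converges as $N\to\infty$, and the limit is a finitary factor of an IID process.
\end{thm}

The Fourier coefficients of a continuous function need not be summable. For instance, on $\Z$ the theorem applies to $J(n)=\beta|n|^{-a}\cos(|n|\log|n|)$ for any $a\in(\frac12,1]$ and small $\beta$, by the uniform convergence of the Hardy--Littlewood series~\cite[Chapter V.4]{zygmund}. For such an interaction, a suitable configuration outside an arbitrarily large box exerts an infinite field at the origin.

Our second application concerns the nearest-neighbor ferromagnet, with weights $\exp(\beta\sum_{uv\in E}\sigma_u\sigma_v)$. Let $\mu^{\rm f}_\beta$ and $\mu^+_\beta$ be its free and plus states. In analogy with the threshold studied by Hutchcroft for percolation~\cite{hutchcroft}, define
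\[ T_\beta(u,v):=\mu^{\rm f}_\beta(\sigma_u\sigma_v),\qquad\beta_{2\to2}:=\sup\{\beta:T_\beta\text{ is a bounded operator on }\ell^2(V)\}. \]
We write $\|M\|$ for the $\ell^2$ operator norm of a matrix $M$, and $M^{>r}$ for the matrix obtained by keeping only the entries whose indices are at distance greater than $r$.

\begin{thm}\label{thm:ising}
Let $G$ be transitive, let $\Gamma$ be its full automorphism group, and let $0<\beta<\beta_{2\to2}$. Then $\mu^{\rm f}_\beta$ and $\mu^+_\beta$ are finitary factors of an IID process. Without transitivity, the same holds whenever
\begin{equation}\label{eq:tail}
 \|T_\beta^{>r}\|\to0\qquad\text{as }r\to\infty.
\end{equation}
\end{thm}

By the Edwards--Sokal coupling, the free FK-Ising measure is then FFIID as well.

\subsection{Discussion and proof overview}

Van den Berg and Steif~\cite{vdbs} showed that the plus state on $\Z^d$ is FFIID exactly when the Gibbs measure is unique. Finitary codings have since been obtained under high-noise and spatial mixing conditions~\cite{hs,spinka-mrf}, for monotone models under uniqueness~\cite{harel}, and for summable long-range interactions~\cite{glo,faipeur}. Exact local sampling has recently been achieved throughout the strict tree uniqueness regime~\cite{local}. None of these results applies to non-summable interactions or to phase coexistence. In the latter regime, Ray and Spinka~\cite{rs} proved that on a nonamenable quasi-transitive graph the plus state is FFIID at very low temperature.

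For the free state, the closest earlier results concern factors of IID which are not required to be finitary, on the $\Delta$-regular tree. There $\tanh\beta_c=(\Delta-1)^{-1}$ and $\tanh\beta_{2\to2}=(\Delta-1)^{-1/2}$. Above $\beta_{2\to2}$ the free state is not a factor of IID, by an argument of Sly (see~\cite{lyons}). Nam, Sly and Zhang~\cite{nsz} constructed a factor for large $\Delta$ and $\tanh\beta\le c(\Delta-1)^{-1/2}$, and a recent preprint~\cite{openai} does so for all $\beta\le\beta_{2\to2}$. Apart from the endpoint, Theorem~\ref{thm:ising} strengthens this to a finitary factor and extends it to all transitive graphs. Its threshold is optimal on trees, and also on $\Z^d$, where $\beta_{2\to2}=\beta_c$.

The interval $(\beta_c,\beta_{2\to2})$ is often non-empty. Let $G$ be transitive, and let $\lambda$ be the norm of its adjacency matrix. Fisher's bound by self-avoiding walks~\cite{fisher} gives $\tanh\beta_{2\to2}\ge1/\lambda$. Comparison with bond percolation and the isoperimetric bound of~\cite{bs} give $\tanh\beta_c\le p_c\le1/(1+\Delta-\lambda)$. Hence $\beta_c<\beta_{2\to2}$ whenever $\lambda\le\Delta/2$. Every finitely generated nonamenable group has such a Cayley graph~\cite{thom}.

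We now describe the proofs. Our starting point is Spinka's work on Poisson representable processes~\cite{spinka-poisson}. There, a process is split into independent pieces, each piece is stochastically dominated by a sparse Bernoulli percolation, and the Borel--Cantelli lemma shows that a given site needs to consult only finitely many pieces. This allows for slowly decaying dependence. Our pieces $Y^n$ are not independent, and they are typically non-zero everywhere. We therefore split the noise as $L=\sum_nL^n$, and couple $Y^n+L^n$ with pure noise so that the two agree \emph{exactly} outside a Bernoulli percolation, which is independent of all the earlier pieces.

On a finite set, this coupling comes from the kernel method introduced by Li~\cite{li} and adapted by Fang and Wang~\cite{fw} to thinned spread measures. It must then be made finitary. On $\Z^d$ we use finite tiles. This is not possible on a nonamenable graph. There we reveal $\xi^n$ gradually, and freeze it wherever the conditional mean of $Y^n$ becomes large, as in Beck's algorithm for the local lemma~\cite{beck}. The frozen regions are finite, and we apply the coupling in each of them.

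For the Ising models, a Hubbard--Stratonovich transformation gives a real field $h$ such that the spins have the law of $\sign(2h+L)$. We construct dynamics for $h$ which contract in $\ell^2$, run them from the past, and let $Y^n$ be the martingale increments obtained by revealing one more step of noise. The dynamics need not coalesce: in Theorem~\ref{thm:ising}, the same dynamics preserve every Gibbs measure. The spectral condition in Theorem~\ref{thm:long-range}, and the convexity it provides, are due to Bauerschmidt and Bodineau~\cite{bb}. Removing the interaction gradually, while controlling covariances by the inequality of Ding, Song and Sun~\cite{dss}, is an idea of Bauerschmidt and Dagallier~\cite{bd}. Both \cite{bb} and \cite{bd} concern log-Sobolev inequalities.

Our criterion is only sufficient, and we do not address the characterization problems for Poisson representable processes posed in~\cite{spinka-poisson}.

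\bigskip
\noindent\textbf{Open problems.}
\begin{enumerate}
\item Is the free state on a regular tree FFIID at $\beta_{2\to2}$?
\item Can the coding radius in Theorem~\ref{thm:ising} be made to have exponential tail on every transitive graph?
\item Which discontinuous symbols can be allowed in Theorem~\ref{thm:long-range}?
\end{enumerate}

\noindent\textbf{Organization.}
Section~\ref{sec:dom} contains the domination results, all of which concern finite sets. Theorems~\ref{thm:main}, \ref{thm:long-range} and~\ref{thm:ising} are proved in Sections~\ref{sec:main}, \ref{sec:long-range} and~\ref{sec:ising}, respectively. The last two can be read independently of each other.

\section{Stochastic domination}\label{sec:dom}

In this section $W$ is a finite set, and $\pi_q$ is the law of Bernoulli percolation of density $q$ on $W$. When each $t_v$ takes only the values $0$ and $t$, the next lemma is \cite[Theorem 1.2]{fw}. The proof is an adaptation of the argument in~\cite{li,fw}.

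\begin{lemma}\label{lem:odds}
Let $(t_v)_{v\in W}$ be random variables in $[0,1)$, and let $a>0$. Suppose that
\[ \E\prod_{v\in A}\frac{t_v}{1-t_v}\le a^{|A|}\qquad\text{for all }A\subset W. \]
Given $(t_v)$, let $\cE$ contain each $v$ independently with probability $t_v$. Then $\cE$ is stochastically dominated by $\pi_q$, where $q=a/(1+a)$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be a non-empty decreasing family of subsets of $W$. Extend its indicator to a multilinear polynomial on $\R^W$, written as
\[ f(x)=\sum_{A\subset W}\hat f(A)\prod_{v\in A}\frac{x_v-q}{\sqrt{q(1-q)}}. \]
By Parseval's identity, $\hat f(\emptyset)=\sum_A\hat f(A)^2=\pi_q(\mathcal D)$. Set $x_v:=1$ for $v\in\cE$, and $x_v:=q-(1-q)\frac{t_v}{1-t_v}$ otherwise. Given $(t_v)$, these variables are independent, with mean $q$ and variance $(1-q)^2\frac{t_v}{1-t_v}$. Thus,
\[ \E f(x)=\pi_q(\mathcal D),\qquad \E f(x)^2=\sum_A\hat f(A)^2a^{-|A|}\,\E\prod_{v\in A}\frac{t_v}{1-t_v}\le\pi_q(\mathcal D). \]
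By multilinearity, $f(x)$ is a linear combination of values of the indicator at supersets of $\cE$. It therefore vanishes unless $\cE\in\mathcal D$. The Cauchy--Schwarz inequality now yields $\P(\cE\in\mathcal D)\ge\pi_q(\mathcal D)$.
\end{proof}

In the next two lemmas, $Z$ is a finite-dimensional standard Gaussian vector, and $Y=Y(Z)\in\R^W$.

\begin{lemma}\label{lem:moment}
Suppose that $Y$ is $\eps$-stable and $|\E Y_v|\le\eps$ for all $v$. Then for all $\lambda>0$ and $A\subset W$,
\[ \E\exp\Big(\lambda\sum_{v\in A}|Y_v|\Big)\le\big(2e^{2\lambda\eps+\lambda^2\eps^2/2}\big)^{|A|}. \]
\end{lemma}

\begin{proof}
Fix signs and let $f:=\sum_{v\in A}\pm Y_v$. By~\eqref{eq:stable}, $|f(z)-f(z')|\le\eps\sqrt{|A|}\,\|z-z'\|_2+\eps|A|$. Hence
\[ g(z):=\inf_{z'}\big\{f(z')+\eps\sqrt{|A|}\,\|z-z'\|_2\big\} \]
is $\eps\sqrt{|A|}$-Lipschitz and satisfies $f-\eps|A|\le g\le f$. Gaussian concentration gives $\E e^{\lambda g}\le e^{\lambda\E g+\lambda^2\eps^2|A|/2}$, and $\E g\le\eps|A|$. Summing the resulting bound on $\E e^{\lambda f}$ over the signs gives the lemma.
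\end{proof}

For $j\ge1$, let $\nu_j$ be the Laplace distribution, with density $f_j(x):=\frac j2e^{-j|x|}$.

\begin{lemma}\label{lem:absorb}
Suppose that $Y$ is $\theta$-stable and $|\E Y_v|\le\theta$ for all $v$. Let $j\ge1$ and $q:=\min\{1,25j\theta\}$. Then $Z$ can be coupled with $L,\tilde L\sim\nu_j^{\otimes W}$ and $F\sim\pi_q$ so that $Z$ and $L$ are independent, $F$ and $\tilde L$ are independent, and
\[ Y_v+L_v=\tilde L_v\qquad\text{for all }v\notin F. \]
\end{lemma}

\begin{proof}
We may assume that $0<25j\theta<1$. Let $t_v:=1-e^{-j|Y_v|}$, and given $Z$, sample $\cE$ as in Lemma~\ref{lem:odds}. Let $\tilde L$ be independent of $(Z,\cE)$. For $v\notin\cE$, put $X_v:=\tilde L_v$. For $v\in\cE$, draw $X_v$ independently from the density proportional to the non-negative function
\[ x\mapsto f_j(x-Y_v)-(1-t_v)f_j(x). \]
Given $Z$, the $X_v$ are independent with densities $f_j(\cdot-Y_v)$. Thus $L:=X-Y$ has law $\nu_j^{\otimes W}$ and is independent of $Z$.

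By convexity,
\[ \frac{t_v}{1-t_v}=e^{j|Y_v|}-1\le j\theta\,e^{|Y_v|/\theta}. \]
Since $2e^{5/2}<25$, Lemma~\ref{lem:moment} with $\lambda=1/\theta$ shows that Lemma~\ref{lem:odds} applies with $a=25j\theta$. By Strassen's theorem, we may sample $F\supset\cE$ with law $\pi_q$, using only $\cE$ and fresh randomness. Then $F$ is independent of $\tilde L$.
\end{proof}

\section{Finitary coding}

We use two standard facts throughout. Compositions of finitary factors are finitary. Also, a greedy algorithm of bounded range, run in the order of IID uniform labels, is finitary, because there is almost surely no infinite path with decreasing labels. In particular, for every $r$ there is an FFIID coloring of the vertices (or edges) with boundedly many colors in which distinct elements at distance at most $r$ have different colors.

The \textbf{$r$-components} of a set of vertices are its connected components when points at distance at most $r$ are declared adjacent.

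\subsection{The general criterion (Theorem~\ref{thm:main})}\label{sec:main}

We first transfer Lemma~\ref{lem:absorb} to the infinite graph.

\begin{lemma}\label{lem:step}
Let $\cU$ be an IID process. Suppose that the following are given as a finitary factor of $\cU$: a set $D\subset V$ with finite $2r$-components, and for each $v\in V$, a function $Y_v$ of variables $(z_u)_{u\in D\cap B_r(v)}$ in $\R^m$. Suppose that, almost surely, $Y$ is $\theta$-stable and each $Y_v$ has Gaussian mean at most $\theta$ in absolute value. Let $F$ be Bernoulli percolation of density $\min\{1,25j\theta\}$, let $\tilde L$ be IID with marginal $\nu_j$, and let $U$ be IID uniform, with $\cU,F,\tilde L,U$ independent.

Then there is a finitary factor $(Z,L)$ of $(\cU,F,\tilde L,U)$ such that, given $\cU$, the variables $(Z_u)_{u\in D}$ and $(L_v)_{v\in V}$ are independent, $Z_u$ is standard Gaussian, $L_v\sim\nu_j$, and $Y_v(Z)+L_v=\tilde L_v$ for all $v\notin F$.
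\end{lemma}

\begin{proof}
The $r$-neighborhoods of the $2r$-components of $D$ are finite and disjoint. Together with the remaining singletons, they partition $V$. For each class $W$, the restriction $Y_W$ depends only on $z_{D\cap W}$. Apply Lemma~\ref{lem:absorb} in $W$, and use $U_W$ to sample $(Z_{D\cap W},L_W)$ from its conditional law given $(F\cap W,\tilde L_W)$ under that coupling. Given $\cU$, different classes use independent inputs, so the joint law is as stated.

To make this equivariant, we enumerate each class according to an independent part of $U$. To make it measurable, we choose the lexicographically smallest point in the polytope of monotone couplings of $\cE$ and $F\cap W$. The construction is finitary because the classes are finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, case (a)]
We may assume that all $\eps_n$ are positive. We start with a finitary coding of $\omega$. At stage $n$, using fresh IID inputs, we shall construct $(\xi^n,L^n)$ finitarily, with two properties:
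\begin{enumerate}
\item Given all inputs of earlier stages, $\xi^n$ is IID standard Gaussian and $L^n$ is an independent IID process with marginal $\nu_n$.
\item Among the fresh inputs are a Bernoulli percolation $F^n$ of density at most $Cn\eps_n\sqrt{r_n}$, where $C=C(\Delta)$, and an IID process $\tilde L^n$ with marginal $\nu_n$, such that $Y^n_v+L^n_v=\tilde L^n_v$ for all $v\notin F^n$.
\end{enumerate}
Let us see why this suffices. The identity $\prod_n(1+t^2/n^2)^{-1}=\pi t/\sinh(\pi t)$ of characteristic functions shows that $L:=\sum_nL^n$ is logistic. By Lemma~\ref{lem:moment}, $\E|Y^n_v|=O(\eps_n)$, so $\sum_nY^n_v$ converges. By the first property, $(\omega,(\xi^n)_n,L)$ has the right law. By the second,
\begin{equation}\label{eq:sum}
 L_v+\sum_nY^n_v=\sum_n\tilde L^n_v+\sum_{n\,:\,v\in F^n}\big(Y^n_v+L^n_v-\tilde L^n_v\big).
\end{equation}
The first sum on the right and the set $\{n:v\in F^n\}$ are read from the input at $v$ alone. This set is almost surely finite by Borel--Cantelli, and each term of the last sum is finitary. Thus~\eqref{eq:sum} is a finitary coding.

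We now carry out stage $n$. Condition on the earlier inputs, and write $Y,\eps,r$ for $Y^n,\eps_n,r_n$. Let $\theta:=C'\eps\sqrt r$, where $C'=C'(\Delta)>2$ is large enough that
\begin{equation}\label{eq:theta}
 2\exp\Big(-\frac{(\theta-2\eps)^2}{2\eps^2}\Big)\le\frac12\Delta^{-4r-1}.
\end{equation}
Take a fresh FFIID coloring with finitely many colors in which distinct vertices at distance at most $2r$ have different colors. Attach to each $u$ an independent Brownian motion $(w_u(t))_{t\le1}$ of the dimension of $\xi^n_u$, and a time $t_u$, initially zero. Define
\[ M_v:=\E_Z\,Y_v\big((w_u(t_u)+\sqrt{1-t_u}\,Z_u)_u\big), \]
where the expectation is over independent standard Gaussians $Z_u$. Go through the colors in order. When the color of $u$ is reached, increase $t_u$ until either $t_u=1$ or $|M_v|\ge\theta$ for some $v\in B_r(u)$.

A ball of radius $r$ contains at most one vertex of each color. Hence this rule is unambiguous and finitary, and $t_u$ is a stopping time for $w_u$ given the stopped paths of the earlier colors. Since $Y_v$ is continuous and grows at most linearly, $M_v$ changes continuously. It starts in $[-\eps,\eps]$ and never changes after reaching $\pm\theta$. So at the end $|M_v|\le\theta$ for all $v$. By the strong Markov property,
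\begin{equation}\label{eq:complete}
 \xi^n_u:=w_u(t_u)+\sqrt{1-t_u}\,Z_u
\end{equation}
is IID standard Gaussian whenever $Z$ is IID standard Gaussian and independent of the coloring and the Brownian motions. Moreover, $M$ is then a conditional expectation of $Y(\xi^n)$.

Let $H:=\{v:|M_v|=\theta\}$. For finite $A$, Jensen's inequality, Lemma~\ref{lem:moment} with $\lambda=(\theta-2\eps)/\eps^2$, and~\eqref{eq:theta} give
\[ \P(A\subset H)\le e^{-\lambda\theta|A|}\,\E\exp\Big(\lambda\sum_{v\in A}|Y_v|\Big)\le\big(\tfrac12\Delta^{-4r-1}\big)^{|A|}. \]
From any vertex there are at most $\Delta^{(4r+1)k}$ sequences of $k$ distinct vertices with steps of length at most $4r$. Thus $H$ almost surely has finite $4r$-components. The set $D:=\{u:t_u<1\}$ lies within distance $r$ of $H$, so its $2r$-components are finite.

As a function of $(Z_u)_{u\in D}$, the field $Y(\xi^n)$ is $\theta$-stable with mean $M$. We apply Lemma~\ref{lem:step} with $j=n$ to obtain $Z$ and $L^n$, and define $\xi^n$ by~\eqref{eq:complete}. Both required properties follow.
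\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, case (b)]
For every $r$, there is an FFIID partition of $\Z^d$ into $k:=7^d$ sets $D_1,\dots,D_k$, each with finite $2r$-components. To see this, work in the $\ell^\infty$ metric, and greedily choose a maximal set of centers at mutual distances greater than $2r$. A ball of radius $6r$ contains at most $7^d$ centers, so we can greedily color the centers with $k$ colors so that those within distance $6r$ differ. Give each vertex the smallest color of a center within distance $2r$ of it. Two vertices of the same color within distance $2r$ receive their color from the same center, so the $2r$-components are bounded.

At stage $n$, take a fresh such partition with $r=r_n$, and condition on it and on the earlier inputs. Let $M^0:=0$, and for $1\le i\le k$ let $M^i$ be the conditional expectation of $Y^n$ given $\xi^n$ on $D_1\cup\dots\cup D_i$. Then $Y^n=\sum_i(M^i-M^{i-1})$. Averaging preserves~\eqref{eq:stable}. Hence, given $\xi^n$ on $D_1\cup\dots\cup D_{i-1}$, the field $M^i-M^{i-1}$ is an $\eps_n$-stable function of $\xi^n_{D_i}$, of range $r_n$ and with means at most $\eps_n$ in absolute value.

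We construct $\xi^n$ on $D_1,\dots,D_k$ successively, applying Lemma~\ref{lem:step} to $M^i-M^{i-1}$ with $j=k(n-1)+i$. Each $j\ge1$ is used exactly once, and the densities of the Bernoulli percolations sum to at most $25k^2\sum_nn\eps_n<\infty$. We conclude as in~\eqref{eq:sum}.
\end{proof}

\subsection{Non-summable interactions (Theorem~\ref{thm:long-range})}\label{sec:long-range}

Adding a constant to $\hat J$ does not change $\mu_N$, so we assume that $0<\hat J<\kappa<1$. Fix $\rho\in(\kappa,1)$ and set
\[ b:=1+\frac1{(1-\kappa)(1-\rho)},\qquad\gamma_1:=1,\qquad\gamma_k:=\frac{(\rho-\kappa)\rho^{k-2}}b\quad(k\ge2). \]
By repeatedly approximating the square root of the remainder from below, we find real even trigonometric polynomials $\hat S_1,\hat S_2,\dots$ such that
\[ 0<\hat J-\hat S_1^2-\dots-\hat S_k^2<\gamma_{k+1}^2\qquad\text{for all }k\ge0. \]
The corresponding convolution operators $S_k$ are symmetric, have finite range, and satisfy $\|S_k\|<\gamma_k$. On each torus, $\sum_kS_k^2$ is convolution with $J_N$.

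Let $\sigma\sim\mu_N$, let $Z_1,Z_2,\dots$ be independent fields of IID standard Gaussians on the torus, and define
\[ \zeta_k:=S_k\sigma+Z_k,\qquad x^n:=(\zeta_1,\dots,\zeta_n),\qquad g^n:=\sum_{k>n}S_k\zeta_k,\qquad h:=g^0. \]
With respect to the product of counting measure and standard Gaussian measure, $(\sigma,\zeta)$ has density proportional to $e^{\langle h,\sigma\rangle}$. This has two consequences. First, $\sigma$ has the law of $\sign(2h+L)$. Second, given $g^n=g$, the density of $x^n$ is proportional to
\begin{equation}\label{eq:density}
 e^{-\|x\|_2^2/2}\prod_v\cosh\big((Sx+g)_v\big),\qquad\text{where}\quad Sx:=\sum_{k\le n}S_kx_k.
\end{equation}
Note that $\|S\|^2<\kappa$. By translation invariance, we also have
\begin{equation}\label{eq:second}
 \E\,\zeta_k(0)^2\le2,\qquad\E\,g^n(0)^2\le2\Big(\sum_{k>n}\gamma_k\Big)^2.
\end{equation}

To resample $x^n$ we use one step of Hamiltonian Monte Carlo, which is known to contract for uniformly log-concave densities (see, e.g.,~\cite{cv}). For arbitrary $x,z\in(\R^n)^{\Z^d}$ and $g\in\R^{\Z^d}$, consider the equation
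\begin{equation}\label{eq:flow}
 x(t)=x\cos t+z\sin t+\int_0^t\sin(t-s)\,S^*\tanh\big(Sx(s)+g\big)\,ds,\qquad0\le t\le\tfrac\pi2,
\end{equation}
and let $H_n(x,g,z):=x(\pi/2)$. Write $\|x\|_\alpha^2:=\sum_ve^{-\alpha|v|}|x_v|^2$. The norm of a finite-range convolution operator with respect to $\|\cdot\|_\alpha$ tends to its $\ell^2$ norm as $\alpha\to0$. Below, uniform continuity refers to the product uniform structure.

\begin{lemma}\label{lem:hmc}
The map $H_n$ is well defined, equivariant and uniformly continuous. For all sufficiently small $\alpha\ge0$, depending on $n$, it is $\kappa$-Lipschitz in $x$ and $(1-\kappa)^{-1}$-Lipschitz in each of $g$ and $z$, with respect to $\|\cdot\|_\alpha$.
\end{lemma}

\begin{proof}
Take $\alpha>0$ so small that $S$ and $S^*$ have norm at most $\sqrt\kappa$ for $\|\cdot\|_\alpha$. Let $y(t)$ be the integral in~\eqref{eq:flow}, which is bounded, and let $a(t):=S(x\cos t+z\sin t)+g$. Then
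\[ y(t)=\int_0^t\sin(t-s)\,S^*\tanh\big(a(s)+Sy(s)\big)\,ds. \]
The right-hand side is a $\kappa$-contraction for $\sup_t\|y(t)\|_\alpha$, so there is a unique solution. For two sets of inputs,
\[ \sup_t\|y(t)-y'(t)\|_\alpha\le(1-\kappa)^{-1}\sup_t\big\|\min\{2,|a(t)-a'(t)|\}\big\|_\alpha, \]
which gives uniform continuity.

Now change one input by an amount of finite norm $\delta$, and let $m:=\sup_t\|x(t)-x'(t)\|_\alpha<\infty$. If that input is $g$ or $z$, then $m\le\delta+\kappa m$. If it is $x$, then
\[ \|x(t)-x'(t)\|_\alpha\le\delta\cos t+\kappa m(1-\cos t). \]
This gives $m\le\delta$, and then the bound $\kappa\delta$ at $t=\pi/2$. The case $\alpha=0$ follows by monotone convergence.
\end{proof}

We apply $H_n,H_{n-1},\dots,H_1$ in turn and output the resulting field. That is, for $\xi^k\in(\R^k)^{\Z^d}$, set $\Psi_0(g):=g$ and
\[ \Psi_n(x,g;\xi):=\Psi_{n-1}\big((x'_1,\dots,x'_{n-1}),\,g+S_nx'_n;\,\xi\big),\qquad x':=H_n(x,g,\xi^n). \]
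The map $\Psi_n$ is uniformly continuous. For small $\alpha\ge0$, its Lipschitz constants in $x$, $g$ and $\xi^n$ are at most
\begin{equation}\label{eq:lip}
 \kappa\rho^{n-1},\qquad1+\frac1{1-\kappa}\sum_{k=0}^{n-1}\rho^k\le b,\qquad\frac{\rho^{n-1}}{1-\kappa},
\end{equation}
respectively. Indeed, by induction the Lipschitz constant in $x'$ is at most $\kappa\rho^{n-2}+b\gamma_n=\rho^{n-1}$ for $n\ge2$, and at most $1$ for $n=1$. Lemma~\ref{lem:hmc} then gives~\eqref{eq:lip}.

\begin{proof}[Proof of Theorem~\ref{thm:long-range}]
Regard fields on the torus as periodic fields on $\Z^d$. By~\eqref{eq:second}, the laws of $(\sigma,(\zeta_k),(g^n))$ are tight. Fix a subsequential limit, and denote it by the same letters. It is translation invariant, it satisfies~\eqref{eq:second} and $g^{n-1}=g^n+S_n\zeta_n$, and $\sigma$ has the law of $\sign(2h+L)$.

On the torus, \eqref{eq:flow} is the Hamiltonian flow associated with~\eqref{eq:density}, with initial momentum $z$. It preserves energy and volume, and hence preserves~\eqref{eq:density} when $z$ is an independent standard Gaussian. Let $\xi^1,\xi^2,\dots$ be IID standard Gaussian on $\Z^d$, independent of everything else. Since $H_n$ is continuous, it follows in the limit that $(H_n(x^n,g^n,\xi^n),g^n)$ has the law of $(x^n,g^n)$. Therefore $h^n:=\Psi_n(x^n,g^n;\xi)$ has the law of $h$, and
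\[ X^n:=2\,\E[h^n\mid\xi] \]
is an $L^2$-bounded martingale for the filtration of $(\xi^n)$. By spin-flip symmetry, $X^0=0$.

Let $\bar h^n$ be defined using the same $\xi$ and an independent sample from any subsequential limit. Apply~\eqref{eq:lip} with a small $\alpha>0$, take expectations, and divide by $\sum_ve^{-\alpha|v|}$. By translation invariance and~\eqref{eq:second},
\[ \E(h^n_0-\bar h^n_0)^2\le Cn\rho^{2n}. \]
Hence the law of $h$ does not depend on the subsequence, and $\mu_N$ converges. Taking both samples from the same limit shows that $2h^n_0-X^n_0\to0$ in $L^2$. Thus $X:=\lim X^n$ has the law of $2h$.

The field $X^n$ is a uniformly continuous function of $(\xi^1,\dots,\xi^n)$, and it is $C\rho^n$-Lipschitz in $\xi^n$ on $\ell^2$. Let $\tilde X^n_v$ be the value of $X^n_v$ when $\xi$ is set to zero outside $B_{r_n}(v)$. We choose increasing $r_n$ so large that $|\tilde X^n_v-X^n_v|\le\rho^n$ for all $\xi$. Then $Y^n:=\tilde X^n-\tilde X^{n-1}$ satisfies the assumptions of Theorem~\ref{thm:main}(b) with $\eps_n=O(\rho^n)$, and $\sum_nY^n=X$. So $X+L$ is FFIID, and so is its sign.
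\end{proof}

\subsection{The $\ell^2$-bounded phase (Theorem~\ref{thm:ising})}\label{sec:ising}

We begin by reducing the first statement of the theorem to the second.

\begin{lemma}\label{lem:tail}
If $G$ is transitive and $0<\beta<\beta_{2\to2}$, then~\eqref{eq:tail} holds.
\end{lemma}

\begin{proof}
Let $\phi_p$ be the FK-Ising measure on a finite graph, let $A$ be a non-empty increasing event, and let $H$ be the Hamming distance of the configuration to $A$. Two inequalities of Grimmett and Piza (see \cite[Theorems 2.53 and 3.45]{grimmett}) state that
\[ \frac d{dp}\log\phi_p(A)\ge4\phi_p(H),\qquad\phi_{p_1}(H\le k)\le c^k\phi_{p_2}(A)\quad(0<p_1<p_2<1), \]
where $c$ depends only on $p_1$ and $p_2$.

Choose $\beta=\beta_0<\beta_1<\beta_2<\beta_{2\to2}$, let $p_i:=1-e^{-2\beta_i}$, and let $A$ be the event that $u$ and $v$ are connected in a large finite subgraph of $G$. Fix $k$. The rows of $T_{\beta_2}$ are square-summable and $G$ is transitive, so $c^kT_{\beta_2}(u,v)\le\frac12$ once $\dist(u,v)$ is large enough. In that case $\phi_p(H)\ge\phi_{p_1}(H)\ge k/2$ for all $p\le p_1$. Integrating the first inequality and exhausting $G$, we get
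\[ T_\beta(u,v)\le e^{-2k(p_1-p_0)}T_{\beta_1}(u,v). \]
Since $T_{\beta_1}$ is bounded, the entries are non-negative and $k$ is arbitrary, the lemma follows.
\end{proof}

From now on we assume~\eqref{eq:tail} and write $T:=T_\beta$. In particular, $\|T\|<\infty$. Ding, Song and Sun~\cite[Corollary 1.3]{dss} proved that in a finite ferromagnetic Ising model with arbitrary external fields, $\Cov(\sigma_u,\sigma_v)$ is at most its value in zero field. Combining this with the FKG and Griffiths inequalities, we have
\begin{equation}\label{eq:dss}
 0\le\Cov(\sigma_u,\sigma_v)\le T(u,v)
\end{equation}
for every Ising model on a finite subgraph of $G$ with couplings in $[0,\beta]$ and arbitrary external fields.

We split each edge into $N$ weak copies. Choose $N$ so large that $s:=\beta/N$ satisfies $4\Delta s\|T\|\le\frac18$. Let $I:=E\times\{1,\dots,N\}$, and call $I_k:=E\times\{k\}$ the $k$-th \textbf{layer}. Write $\Pi_k$ for the coordinate projection onto $I_k$, and define $I_{\ge k}$, $\Pi_{\ge k}$, etc.\ accordingly. For $i=(e,k)$, we write $v\in i$ if $v$ is an endpoint of $e$. The distance between two indices is the least distance between their endpoints.

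Let $\sigma$ have law $\mu^{\rm f}_\beta$ or $\mu^+_\beta$. With independent standard Gaussians $(Z_i)_{i\in I}$, define
\[ \zeta_i:=\sqrt s\sum_{v\in i}\sigma_v+Z_i,\qquad h_v(x):=\sqrt s\sum_{i\ni v}x_i\quad(x\in\R^I). \]
For an index $i$ with endpoints $u,v$, the conditional density of $\zeta_i$ multiplied by $e^{s\sigma_u\sigma_v}$ is proportional to $\exp(\sqrt s\,\zeta_i(\sigma_u+\sigma_v)-\zeta_i^2/2)$. The DLR equations therefore give the following.
\begin{itemize}
\item Given $\zeta$, the spins are independent with external fields $h_v(\zeta)$. Thus $\sigma$ has the law of $\sign(2h(\zeta)+L)$.
\item Let $\Lambda\subset I$ be finite, with set of endpoints $V(\Lambda)$. Given $\zeta_{I\setminus\Lambda}$, the density of $\zeta_\Lambda$ is proportional to
\begin{equation}\label{eq:cond}
 \prod_{i\in\Lambda}e^{-\zeta_i^2/2}\prod_{v\in V(\Lambda)}\cosh h_v(\zeta).
\end{equation}
\end{itemize}
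Define a matrix on $I$ by $\sA(i,j):=2s\sum_{u\in i,\,v\in j}T(u,v)$. The incidence matrix of $G$ has squared norm at most $2\Delta$, so
\begin{equation}\label{eq:A}
 \|\sA\|<\infty,\qquad\|\Pi_k\sA\Pi_k\|\le\tfrac18,\qquad\|\sA^{>r}\|\le4\beta\Delta\|T^{>r}\|\to0.
\end{equation}
Thus the dependence within a single layer is weak, even though the total dependence may be strong.

For $i\in\Lambda$, let $z\mapsto Q_{\Lambda,i}(x,z)$ be the increasing map which sends the standard Gaussian law to the conditional law of $\zeta_i$ given $\zeta_{I\setminus\Lambda}=x_{I\setminus\Lambda}$, as specified by~\eqref{eq:cond}.

\begin{lemma}\label{lem:quantile}
The function $Q_{\Lambda,i}$ is $\sqrt2$-Lipschitz in $z$, and $\sA(i,j)$-Lipschitz in $x_j$ for each $j\notin\Lambda$.
\end{lemma}

\begin{proof}
Integrating out $\Lambda\setminus\{i\}$ shows that the density of $\zeta_i$ is proportional to $e^{-\psi(t,x)}$, where $\psi=t^2/2-\log\mathcal Z$. Here $\mathcal Z$ is the partition function of an Ising model on $V(\Lambda)$. Each index in $\Lambda\setminus\{i\}$ contributes a coupling $s$, the index $i$ contributes a field $\sqrt s\,t$ at its endpoints, and each $j\notin\Lambda$ contributes a field $\sqrt s\,x_j$ at its endpoints. By~\eqref{eq:dss},
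\[ \partial_t^2\psi\ge1-4s\ge\tfrac12,\qquad|\partial_t\partial_{x_j}\psi|\le\tfrac12\sA(i,j). \]
The bound in $z$ is the one-dimensional case of Caffarelli's contraction theorem~\cite{caffarelli}: the increasing map from the standard Gaussian law to a density $e^{-\psi}$ with $\psi''\ge c$ is $c^{-1/2}$-Lipschitz.

Suppose that $x$ and $x'$ differ only at $j$, and let $\delta:=\sA(i,j)|x_j-x'_j|$. Then $\partial_t\psi(t+\delta,x')\ge\partial_t\psi(t,x)$ for all $t$. So the law under $x'$, shifted down by $\delta$, has a non-increasing likelihood ratio with respect to the law under $x$, and is stochastically dominated by it. This means that $Q_{\Lambda,i}(x',z)\le Q_{\Lambda,i}(x,z)+\delta$. The roles of $x$ and $x'$ are symmetric.
\end{proof}

To \textbf{resample} an ordered finite block $\Lambda$, we draw its coordinates one at a time by the maps $Q_{\Lambda',i}$ with fresh Gaussian noise, where $\Lambda'$ is the part of the block not yet drawn. This preserves the law of $\zeta$. Blocks with disjoint sets of endpoints do not interact and may be resampled simultaneously. An \textbf{update} is a finite composition of such simultaneous resamplings, with blocks of bounded diameter. It is a finite-range map $K(x,z)$ of the state $x$ and the noise $z$. By Lemma~\ref{lem:quantile}, it is Lipschitz on $\ell^2$ in both arguments.

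The blocks and their orders will be determined locally by an FFIID process $\omega$, consisting of IID uniform labels and finitely many edge colorings. All bounds below are uniform in $\omega$. Placing variables on edges is harmless: they can be stored at the endpoint with the smaller label, in the slot given by the rank of the other endpoint among its neighbors.

Let $\Lip(K)$ be the matrix whose $(i,j)$ entry is the Lipschitz constant of $K_i$ in $x_j$, taken uniformly over all other variables. Inequalities between vectors or matrices are understood entrywise. We have $|K(x,z)-K(x',z)|\le\Lip(K)|x-x'|$ and $\Lip(K\circ K')\le\Lip(K)\Lip(K')$. Compositions always use independent noise.

\begin{lemma}\label{lem:contract}
For each $1\le k\le N+1$, there is an equivariant update $K_k$ which changes only coordinates in $I_{\ge k}$ and satisfies $\|\Pi_{\ge k}\Lip(K_k)\Pi_{\ge k}\|\le\frac12$.
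\end{lemma}

\begin{proof}
We use downward induction, starting with the identity for $k=N+1$. Given $K_{k+1}$, set
\[ R:=\Pi_{>k}\Lip(K_{k+1})\Pi_{>k},\qquad P:=\sum_{t\ge0}R^t\,\Pi_{>k}\Lip(K_{k+1})\Pi_{\le k}. \]
Then $P$ is bounded. Let $K'$ be the $\ell$-fold composition of $K_{k+1}$, where $\ell$ will be chosen last. We have
\begin{equation}\label{eq:inner}
 \Pi_{>k}\Lip(K')\le P+R^\ell.
\end{equation}
In particular, $\|\Lip(K')\|$ is bounded uniformly in $\ell$.

By~\eqref{eq:A}, we may fix $r$ such that $\|\sA^{>r}\|\,\|P\|\le\frac18$ for all $\omega$. For $i\in I_k$, consider the block
\[ \Lambda_i:=\{i\}\cup\{j\in I_{>k}:\dist(i,j)\le r\}, \]
ordered with $i$ first and then by layer and label. Include in $\omega$ a coloring of the edges with finitely many colors in which distinct edges within distance $2r+2$ have different colors. Blocks whose indices $i$ have the same color then have disjoint sets of endpoints. Define an update $\Phi$ as follows. For each color in turn, apply $K'$ and then resample all $\Lambda_i$ with $i$ of that color. Finish with one more application of $K'$.

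Run $\Phi$ with the same noise from two states which differ at finitely many coordinates, all in $I_{\ge k}$. Let $\delta$ be the vector of absolute differences at the start, let $a:=\Pi_k\delta$, and let $a'$ be the vector of absolute differences on $I_k$ at the end. Each coordinate of $I_k$ is changed once, so at all times the difference on $I_{\le k}$ is at most $a+a'$.

The difference just before any application of $K'$ is at most $M\delta$, where $M$ is the sum of the Lipschitz matrices of the corresponding initial segments of $\Phi$. The norm of $M$ is bounded uniformly in $\ell$. By~\eqref{eq:inner}, the difference on $I_{>k}$ just after any application of $K'$ is at most
\begin{equation}\label{eq:after}
 P(a+a')+R^\ell M\delta.
\end{equation}
The new value at $i\in I_k$ is produced by $Q_{\Lambda_i,i}$, which sees no coordinate of $I_{>k}$ within distance $r$ of $i$. Lemma~\ref{lem:quantile} and~\eqref{eq:after} thus give
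\[ a'\le B(a+a')+\Pi_k\sA R^\ell M\delta,\qquad B:=\Pi_k(\sA+\sA^{>r}P)\Pi_k. \]
Here $\|B\|\le\frac14$. Since $a'$ has finite support and $(1-B)^{-1}=\sum_tB^t$ has non-negative entries,
\[ a'\le B_1a+(1-B)^{-1}\Pi_k\sA R^\ell M\delta,\qquad B_1:=(1-B)^{-1}B,\qquad\|B_1\|\le\tfrac13. \]
Using~\eqref{eq:after} for the last application of $K'$, we obtain
\[ \Pi_{\ge k}\Lip(\Phi)\Pi_{\ge k}\le H+D_\ell,\qquad H:=B_1+P(\Pi_k+B_1), \]
where $D_\ell$ is a non-negative matrix of norm $O(2^{-\ell})$.

The matrix $H$ does not depend on $\ell$, and it satisfies $H=H\Pi_k$ and $\Pi_kH=B_1$. Hence $H^t=HB_1^{t-1}$, and we can fix $t$ with $\|H^t\|\le\frac14$. Finally, choose $\ell$ so large that $\|(H+D_\ell)^t\|\le\frac12$. Since $\Phi$ does not change $I_{<k}$, its $t$-fold composition is the required $K_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
By Lemma~\ref{lem:tail}, we may assume~\eqref{eq:tail}. Let $K:=K_1$ be given by Lemma~\ref{lem:contract}, so that $\|\Lip(K)\|\le\frac12$. Let $\xi^1,\xi^2,\dots$ be independent copies of its noise, with $\omega$, $\xi$ and $\zeta$ independent. Define
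\[ f^n(x):=2h\big(K(\cdot,\xi^1)\circ\dots\circ K(\cdot,\xi^n)(x)\big),\qquad X^n:=\E[f^n(\zeta)\mid\omega,\xi]. \]
For every $\omega$, the update preserves the law of $\zeta$. So $f^n(\zeta)$ has the law of $2h(\zeta)$, and $(X^n_v)_n$ is an $L^2$-bounded martingale. The field $X^n$ has range $O(n)$, and it is $O(2^{-n})$-Lipschitz in $\xi^n$ on $\ell^2$. Theorem~\ref{thm:main}(a) therefore applies to $Y^1:=X^1$ and $Y^n:=X^n-X^{n-1}$, $n\ge2$. It shows that $X+L$ is FFIID, where $X:=\lim X^n$.

It remains to show that $X$ has the law of $2h(\zeta)$. This is the only step which depends on the choice of Gibbs measure. The free and plus states are positively associated, and satisfy~\eqref{eq:dss} as limits of finite-volume measures. Hence $\zeta$ is positively associated, and its covariance matrix has norm at most $1+\|\sA\|$.

Fix $\omega$, $\xi$ and $v$. The function $f^n_v$ depends on finitely many coordinates, and it is $a_i$-Lipschitz in $x_i$ for a finitely supported vector $a\ge0$ with $\|a\|_2=O(2^{-n})$. Let $g(x):=\sum_ia_ix_i$. Both $g+f^n_v$ and $g-f^n_v$ are increasing, so their covariance is non-negative. In other words,
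\[ \Var\big(f^n_v(\zeta)\mid\omega,\xi\big)\le\Var\big(g(\zeta)\mid\omega,\xi\big)\le(1+\|\sA\|)\|a\|_2^2=O(4^{-n}). \]
Thus $f^n_v(\zeta)\to X_v$ in $L^2$ for every $v$, and $X$ has the law of $2h(\zeta)$. The process $\sign(X+L)$ is then a finitary factor of IID with the law of $\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bb} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276, 2019.

\bibitem{bd} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem{beck} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures Algorithms} 2, 1991.

\bibitem{bs} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1, 1996.

\bibitem{vdbs} J.~van den Berg and J.~E. Steif. On the existence and nonexistence of finitary codings for a class of random fields. \emph{Ann. Probab.} 27, 1999.

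\bibitem{caffarelli} L.~A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.

\bibitem{cv} Z.~Chen and S.~S. Vempala. Optimal convergence rate of Hamiltonian Monte Carlo for strongly logconcave distributions. \emph{Theory Comput.} 18, 2022.

\bibitem{dss} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem{local} Exact local sampling from coupling independence. arXiv:2612.31093, 2026.

\bibitem{faipeur} C.~Faipeur. Factor of i.i.d.\ with polynomial tails for the long-range Ising model. arXiv:2609.18758, 2026.

\bibitem{fw} X.~Fang and T.~Wang. A note on a result of Chen Li: the thinning problem via the kernel method. arXiv:2609.18458, 2026.

\bibitem{fisher} M.~E. Fisher. Critical temperatures of anisotropic Ising lattices. II. General upper bounds. \emph{Phys. Rev.} 162, 1967.

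\bibitem{glo} A.~Galves, E.~L\"ocherbach and E.~Orlandi. Perfect simulation of infinite range Gibbs measures and coupling with their finite range approximations. \emph{J. Stat. Phys.} 138, 2010.

\bibitem{grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{hs} O.~H\"aggstr\"om and J.~E. Steif. Propp--Wilson algorithms and finitary codings for high noise Markov random fields. \emph{Combin. Probab. Comput.} 9, 2000.

\bibitem{harel} M.~Harel and Y.~Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. \emph{Electron. J. Probab.} 27, 2022.

\bibitem{hutchcroft} T.~Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{li} C.~Li. On $p$-spread measures. arXiv:2609.08967, 2026.

\bibitem{lyons} R.~Lyons. Factors of IID on trees. \emph{Combin. Probab. Comput.} 26, 2017.

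\bibitem{nsz} D.~Nam, A.~Sly and L.~Zhang. Ising model on trees and factors of IID. \emph{Comm. Math. Phys.} 389, 2022.

\bibitem{openai} OpenAI. The sharp factor-of-IID threshold for the free Ising model on regular trees. Preprint, github.com/openai/math, September 2026.

\bibitem{rs} G.~Ray and Y.~Spinka. Characterizations of amenability through stochastic domination and finitary codings. arXiv:2304.13784, 2023.

\bibitem{spinka-mrf} Y.~Spinka. Finitary codings for spatial mixing Markov random fields. \emph{Ann. Probab.} 48, 2020.

\bibitem{spinka-poisson} Y.~Spinka. Finitary codings and stochastic domination for Poisson representable processes. arXiv preprint, June 2025.

\bibitem{thom} A.~Thom. A remark about the spectral radius. \emph{Int. Math. Res. Not.}, 2015.

\bibitem{zygmund} A.~Zygmund. \emph{Trigonometric Series}, Vol.~I. Cambridge University Press, 1959.

\end{thebibliography}

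\end{document}
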